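\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\title[The Birkhoff normal form determines a generic well]{The Semiclassical Birkhoff Normal Form determines a generic electromagnetic well}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Qb}{\overline{\mathbf{Q}}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\grandO}{\mathcal{O}}
\newcommand{\Ph}{\mathcal{P}_{\hbar}}
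\newcommand{\J}{\mathsf{J}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\Sym}{\mathfrak{S}}

\begin{document}

\begin{abstract}
We study the semiclassical magnetic Schr\"odinger operator on a Riemannian manifold of any dimension, near a non-degenerate minimum of the electric potential. For generic data, we prove that the expansions of the first eigenvalues determine the Taylor series of the metric, of the magnetic field and of the potential, up to isometry and the sign of the field. No symmetry is assumed. In particular, a generic analytic potential well on $\R^d$ is determined, among all analytic wells, by the bottom of the spectrum of $-\hbar^2\Delta+V$.
\end{abstract}

\maketitle

\section{\textbf{Introduction}}

A semiclassical Birkhoff normal form turns the Taylor series of a Hamiltonian at a well into asymptotic expansions of the first eigenvalues. The method is due to Sj\"ostrand \cite{Sj}, and resonant wells were treated by Charles and V\~u Ng\d{o}c \cite{CV}. For the magnetic Laplacian, normal forms were built by Raymond and V\~u Ng\d{o}c in the plane \cite{RV}, and by Morin on Riemannian manifolds of even dimension \cite{Mo}. This paper is about the opposite direction: do the expansions determine the geometry?

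For $-\hbar^2\Delta+V$, Guillemin and Uribe \cite{GU1} recovered the Taylor series of $V$ when $V$ is even in each variable. In dimension one, Colin de Verdi\`ere and Guillemin \cite{CG} replaced this symmetry by the condition $V'''(0)\neq0$. Hezari \cite{He} treated potentials of the form $f(x_1^2,\dots,x_d^2)+x_d^3g(x_1^2,\dots,x_d^2)$, and \cite{GU2} deals with the plane under one symmetry. Magnetic fields have been recovered in the radial case, by Guillemin and Wang \cite{GW} and by Farrell, Holloway and Savale \cite{FHS}. A symmetry is also required in the related results on analytic domains \cite{ISZ,Ze}. At a well, its role is to make the equations for the Taylor coefficients triangular. Without it, the first equations are underdetermined. To our knowledge, whether a generic well is determined by its first eigenvalues was open in every dimension $d\geq2$, even for the Euclidean metric and without magnetic field.

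We answer this question positively in all dimensions, and we recover the metric and the magnetic field together with the potential. The operator is that of \cite{Mo}, with a confining electric potential added. There is a reason to add it. In a purely magnetic well the first eigenvalues only see the lowest Landau level, so they provide a series in $d/2+1$ variables, while the field depends on $d$ variables. In an electric well they provide a series in $d+1$ variables.

\subsection{Definition of the operator}

Let $(M,g)$ be a connected Riemannian manifold of dimension $d\geq2$, possibly with boundary. Let $A$ be a smooth real $1$-form, $B=\dd A$, and let $V$ be a smooth real function. We consider the Dirichlet realization of
$$\Ph=(i\hbar\dd+A)^*(i\hbar\dd+A)+V,$$
whose classical Hamiltonian is $H(q,p)=|p-A(q)|_g^2+V(q)$.

\begin{assumption}\label{well}
The potential $V$ vanishes at an interior point $q_0$, where its Hessian is positive definite. Outside any neighborhood of $q_0$, it is bounded from below by a positive constant.
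\end{assumption}

We then call $W=(M,g,A,V)$ a \emph{well}. For each $j\geq 1$ and $\hbar$ small enough, $\Ph$ has a $j$-th eigenvalue $\lambda_j(\hbar)$ below its essential spectrum.

\subsection{Local coordinates and generic wells}

We take normal coordinates at $q_0$ which diagonalize the Hessian of $V$, and the radial gauge:
\begin{equation}\label{normalized}
\sum_jg_{ij}(x)x_j=x_i,\qquad\sum_jA_j(x)x_j=0,\qquad V(x)=\sum_jv_jx_j^2+O(|x|^3).
\end{equation}
We work in one of the following four \emph{classes} of wells:
\begin{itemize}
\item[$(\mathrm{I})$] $g$, $A$ and $V$ are arbitrary;
\item[$(\mathrm{II})$] $g$ is flat;
\item[$(\mathrm{III})$] $A=0$;
\item[$(\mathrm{IV})$] $g$ is flat and $A=0$.
\end{itemize}
Conditions \eqref{normalized} are linear with rational coefficients. In each class, the Taylor series of $(g,A,V)$ is therefore described by a sequence $c=(c_1,c_2,\dots)$ of free coefficients, finitely many in each degree. Let $\Sym$ be the finite group generated by the signed permutations of the coordinates and by the time reversal $A\mapsto-A$. It acts linearly on $c$ and does not change the spectrum.

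A well is \emph{generic in its class} if the numbers $c_i$ are algebraically independent over $\Q$. This only excludes countably many algebraic hypersurfaces, each in a space of finite jets. Generic wells are thus residual in any Fr\'echet space of smooth or analytic data in which the finite jets at $q_0$ can be varied freely. There are also explicit examples. Let $\pi_j$, $\pi_\alpha$ be distinct primes, and let $\epsilon_\alpha$ be nonzero rational numbers, small and decaying fast enough. By the Lindemann--Weierstrass theorem,
$$V(x)=\sum_je^{\sqrt{\pi_j}}x_j^2+e^{-|x|^2}\sum_{|\alpha|\geq3}\epsilon_\alpha e^{\sqrt{\pi_\alpha}}x^\alpha$$
is an analytic well on $\R^d$ which is generic in class (IV).

\subsection{The normal form}

We give the degree $1$ to $x$ and $p$, and the degree $2$ to $\hbar$. We write $\grandO_N$ for the formal series with no term of degree less than $N$, and $H=H_2+H_3+\cdots$. The quadratic form $H_2$ is positive definite. Hence $H_2=\sum\omega_jI_j^0$, where $\omega_j>0$ and $I_j^0=\frac12(X_j^2+P_j^2)$ in suitable linear symplectic coordinates.

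The well is \emph{non-resonant} if $k\cdot\omega\neq0$ for all $k\in\Z^d\setminus\{0\}$. There is then a formal symbol $G\in\grandO_3$ such that, denoting the Weyl quantization by a hat,
\begin{equation}\label{BNF}
U^{-1}\Ph U=F(\hat I^0_1,\dots,\hat I_d^0,\hbar),\qquad U=e^{i\hat G/\hbar}.
\end{equation}
The formal series $F$ is unique, and is called the \emph{normal form}. We use the following known result; see \cite{Sj}, \cite{CV}, \cite[Chapter 14]{DS}, and \cite{Ma} for the magnetic harmonic approximation. Agmon estimates reduce the statement on $M$ to the one on $\R^d$.

\begin{theorem*}[Sj\"ostrand]
Let $e_1\leq e_2\leq\cdots$ be the numbers $(k+\frac12)\cdot\omega$, $k\in\N^d$, repeated with multiplicity. Then $\lambda_j(\hbar)=\hbar e_j+o(\hbar)$. If the well is non-resonant and $e_j=(k+\frac12)\cdot\omega$, then $\lambda_j(\hbar)$ has the asymptotic expansion $F(\hbar(k+\frac12),\hbar)$.
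\end{theorem*}

The signed permutations of the variables $I_j$ act on the coefficients of $F$. We call \emph{spectral invariant} a polynomial in these coefficients, over the field $\Qb$ of algebraic numbers, which is fixed by this action.

\subsection{Main results}

\begin{theorem}\label{main}
Let $W$ and $W'$ be two wells of the same dimension and in the same class. Assume that $W$ is generic in this class, and that for every fixed $j$,
$$\lambda_j(\hbar)-\lambda_j'(\hbar)=O(\hbar^\infty)$$
along some sequence $\hbar\to0$. Then the Taylor series \eqref{normalized} of $W$ and $W'$ coincide, up to an element of $\Sym$.
\end{theorem}

No genericity is required of $W'$. For analytic data the conclusion is global.

\begin{corollary}\label{analytic}
Assume moreover that $(g,B,V)$ and $(g',B',V')$ are real analytic, and that $M$ and $M'$ are complete, simply connected and without boundary. Then there is an isometry $\Phi:M\to M'$ such that
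$$\Phi^*V'=V,\qquad\Phi^*B'=\pm B.$$
In particular, a generic analytic potential well on $\R^d$ is determined among all analytic potential wells, up to a Euclidean motion, by the first eigenvalues of $-\hbar^2\Delta+V$ modulo $O(\hbar^\infty)$.
\end{corollary}

We deduce Theorem \ref{main} from a more precise statement. It shows that each finite jet can be read from finitely many coefficients of $F$, outside an algebraic hypersurface.

\begin{theorem}[Rational reconstruction]\label{rational}
Fix a class, and let $\Pi\in\Q[c]$ be a $\Sym$-invariant polynomial. There are spectral invariants $\rho_0$ and $\rho_1$ such that
$$\rho_0\,\Pi=\rho_1$$
at every non-resonant well of the class, and $\rho_0$ does not vanish at any generic well.
\end{theorem}

We do not know whether every analytic well is determined by its first eigenvalues. The proof also gives no bound on the number of coefficients of $F$ needed for a given jet.

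\subsection{Organization and strategy}

We do not solve for the Taylor coefficients one at a time. In section 2, we show that if two generic wells have the same normal form, then every first variation of $F$ obtained by perturbing the potential of one well is also a first variation for the other. Passing from a generic uniqueness problem to a problem on tangent spaces is the strategy of the generic Torelli theorems of algebraic geometry \cite{CaG,Do,CDT}, from which we borrow it.

In section 3, we write these variations as Laplace integrals. Their phase $S$ is the action of the complex trajectories which come back to their initial position. These \emph{loops} are close to the chords of Berry \cite{Be}. Section 4 collects the generic properties that we need. In section 5, we prove that the space of first variations determines $S$, up to a change of variables depending on the parameters of the loop. The idea, familiar from the theory of $\mathcal D$-modules, is to find a differential equation satisfied by all the variations and to look at its symbol. In section 6, we recover the Hamiltonian from $S$. The main results are proved in section 7.

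\section{\textbf{Variations of the normal form}}

\subsection{Formal wells}

We need complex Taylor series. A \emph{formal well} in a given class is any sequence $c$ of complex numbers. It is \emph{generic} if these are algebraically independent over $\Q$, or equivalently over $\Qb$. It defines a formal operator $\Ph$ on half-densities, whose Weyl symbol is $H+\hbar^2V_g(x)$, where $V_g$ depends only on $g$. From now on $x\cdot p=\sum x_jp_j$ and $|p|^2=p\cdot p$ are bilinear. We set $\{a,b\}=\partial_pa\cdot\partial_xb-\partial_xa\cdot\partial_pb$ and $X_a=\{a,\cdot\}$.

The eigenvalues of $X_{H_2}$ are of the form $\pm i\omega_j$. A \emph{labelling} is a choice of $(\omega_1,\dots,\omega_d)$, and two labellings differ by a signed permutation. Generic wells are non-resonant, since $\omega_j=\pm2\sqrt{v_j}$ when $A=0$. For a labelled non-resonant well, there are linear coordinates $(z,\zeta)$ in which
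$$H_2=\sum_j\omega_jI_j^0,\qquad I_j^0=z_j\zeta_j,$$
and the symplectic form is a fixed multiple of $\sum\dd z_j\wedge\dd\zeta_j$. For a real well, $z_j=(X_j-iP_j)/\sqrt2$ and $\zeta_j=\bar z_j$.

The construction \eqref{BNF} is purely algebraic and only divides by the numbers $k\cdot\omega$. So it applies to formal wells. Each coefficient of $F$ is a function of finitely many $c_i$. It is algebraic over $\Q(c)$, and holomorphic near every labelled non-resonant well. A change of labelling acts on $F$ by a signed permutation of the $I_j$. Hence spectral invariants belong to $\Qb(c)$ and are continuous at every non-resonant well. Setting $\hbar=0$ gives the classical normal form $H=F(I,0)$. The formal actions $I_j=I_j^0+\grandO_3$ are uniquely determined by $H$.

Sections 2 to 6 are devoted to the following theorem.

\begin{theorem}\label{core}
Two labelled generic formal wells $W$, $W'$ of the same class which have the same normal form differ by an element of $\Sym$.
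\end{theorem}

\subsection{First variations}

A sequence $\dot c$ defines a first variation $\dd F_W(\dot c)$ of the normal form. We write $\dd F_W(x^\alpha)$ for the variation $\dot V=x^\alpha$, $\dot g=\dot A=0$.

\begin{lemma}\label{tangent}
Let $W$, $W'$ be as in Theorem \ref{core}. For every $\alpha$ with $|\alpha|\geq3$, there is a variation $\dot c'$ of $W'$ such that $\dd F_W(x^\alpha)=\dd F_{W'}(\dot c')$.
\end{lemma}

\begin{proof}
The coefficients of $W$ are algebraically independent. So there is a derivation $\partial$ of the field $\C$ which sends the coefficient of $x^\alpha$ in $V$ to $1$, and all the other $c_i$ to $0$. The coefficients of $F$ are algebraic functions over $\Q$, so the chain rule holds for $\partial$ at generic wells. Apply $\partial$ to each coefficient of the identity $F_W=F_{W'}$, and set $\dot c'_i=\partial c_i'$.
\end{proof}

\section{\textbf{The action of the loops}}

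In this section $W$ is a labelled generic formal well. Let $\theta=(\theta_1,\dots,\theta_d)$, and let $\K$ be an algebraic closure of $\C(e^{\theta_1},\dots,e^{\theta_d})$. The derivations $\partial_{\theta_j}$ act on $\K$. We denote by $\phi_\theta$ the formal flow of $\theta\cdot I$ at time $-i$. Its linear part is
$$\phi_\theta^0:(z_j,\zeta_j)\mapsto(e^{\theta_j}z_j,e^{-\theta_j}\zeta_j).$$
A \emph{loop} is a pair formed by a point and its image by $\phi_\theta$, when both have the same position $x$.

\subsection{Linear loops}

Let $L=\{x=0\}$, which we identify with $\C^d_p$, and let
$$Q_j=I_j^0|_L,\qquad Q=(Q_1,\dots,Q_d).$$
Note that $\sum\omega_jQ_j=|p|^2$. Let $\J_j=-iX_{I_j^0}$. This linear map multiplies $z_j$ by $1$, $\zeta_j$ by $-1$, and the other coordinates by $0$. For $\xi\in L$, we have $\phi^0_\theta(w-\xi)=w+\xi$ if and only if
\begin{equation}\label{linloop}
w=\sum_js_j\J_j\xi,\qquad s_j=\coth\frac{\theta_j}2.
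\end{equation}
The position and the actions of this linear loop are
\begin{equation}\label{position}
x=-i\sum_js_j\nabla Q_j(\xi),\qquad I_j^0(w\pm\xi)=(1-s_j^2)Q_j(\xi).
\end{equation}
The map $\xi\mapsto x$ is invertible for $s=\omega$, hence for generic $s$. For a polynomial $G$ on the phase space, we set
$$[G]_0=G(w+\xi)-G(w-\xi),$$
with $w$ given by \eqref{linloop}. It is a polynomial in $(\xi,s)$.

\subsection{The action}

For $\theta=t\omega$ and $t$ small, $\phi_\theta^0$ sends $\xi\in L$ to a point of position $-2it\xi+O(t^2)$. So, for generic $\theta$, the map $\phi_\theta$ has a generating function $\Sigma\in\K[[x,y]]$ starting in degree two:
$$\phi_\theta(y,-i\partial_y\Sigma)=(x,i\partial_x\Sigma).$$
We define the \emph{action} $S(x,\theta)=\Sigma(x,x,\theta)$. There is one loop above each $x$, and we write its ends as $(x,\bar p\mp\xi)$, with $\bar p,\xi\in\K[[x]]^d$. The definition of $\Sigma$ and the Hamilton--Jacobi equation give
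\begin{equation}\label{derS}
\partial_xS=-2i\xi,\qquad u_j:=\partial_{\theta_j}S=I_j(x,\bar p\pm\xi).
\end{equation}
In particular, by \eqref{position},
\begin{equation}\label{leading}
S=-ix\cdot\xi+\grandO_3,\qquad u_j=(1-s_j^2)Q_j(\xi)+\grandO_3,
\end{equation}
and the quadratic part of $S$ is non-degenerate. The action transforms as a function under changes of coordinates. It is unchanged by gauge transformations and by time reversal.

For a formal series $G(x,p)$, we set $[G]=G(x,\bar p+\xi)-G(x,\bar p-\xi)$.

\begin{lemma}\label{varS}
Let $G\in\grandO_N$, $N\geq3$. If the actions $I$ are replaced by $I\circ\exp X_G$, then $S$ is replaced by $S-i[G]+\grandO_{2N-2}$.
\end{lemma}

\begin{proof}
The generating function $\Sigma_t$ of $\exp(-tX_G)\circ\phi_\theta\circ\exp(tX_G)$ solves
\begin{equation}\label{HJ}
\partial_t\Sigma_t=-i\big(G(x,i\partial_x\Sigma_t)-G(y,-i\partial_y\Sigma_t)\big).
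\end{equation}
Thus $\Sigma_t-\Sigma_0\in\grandO_N$, and the right-hand side differs from its value at $t=0$ by $\grandO_{2N-2}$.
\end{proof}

\subsection{A trace formula}

We introduce the space
$$\mathcal M=(2\pi\hbar)^{-d/2}e^{-S/\hbar}\,\K[[x,\hbar]].$$
Laplace's method defines a formal integral $\int\cdot\,\dd x:\mathcal M\to\K[[\hbar]]$, which commutes with $\hbar\partial_{\theta_j}$ and $\hbar^2\partial_\hbar$. To a series $\dot F(I,\hbar)$ we associate
$$Z[\dot F]=\dot F(-\hbar\partial_\theta,\hbar)\prod_j\Big(2\sinh\frac{\theta_j}2\Big)^{-1}\in\K[[\hbar]].$$
A variation $\dot c$ of the well produces a variation of the operator of the form
$$\dot{\mathcal P}_\hbar=\sum_{j+|\beta|\leq2}f_{j\beta}(x)\,\hbar^j(\hbar D)^\beta,\qquad f_{j\beta}\in\C[[x]],\quad D=-i\partial_x.$$

\begin{proposition}\label{trace}
There are elements $m_{j\beta}\in\mathcal M$, independent of $\dot c$, such that
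$$Z[\dd F_W(\dot c)]=\sum_{j+|\beta|\leq2}\int f_{j\beta}\,m_{j\beta}\,\dd x.$$
Moreover $m_{00}=(2\pi\hbar)^{-d/2}e^{-S/\hbar}a$, where $a$ is invertible in $\K[[x,\hbar]]$.
\end{proposition}

\begin{proof}
Every generic formal well is the image of a real one by an automorphism of $\C$ fixing $\Qb$. The statement is preserved by such automorphisms. It is also preserved by a change of labelling, which acts on $\theta$ by a signed permutation. So we may assume that $W$ and $\dot c$ are real, that $\omega_j>0$, and that $\theta_j>0$.

We rescale $x$ by $\hbar^{1/2}$. Then $\Ph$ and $U$ become series in $\hbar^{1/2}$ of differential operators with polynomial coefficients, and $U$ is formally unitary. Let $h_k$ be the normalized joint eigenfunctions of the $\hat I_j^0$. The formal eigenvalue $F(\hbar(k+\frac12),\hbar)$ has the eigenfunction $Uh_k$, so its first variation is $\langle\dot{\mathcal P}_\hbar Uh_k,Uh_k\rangle$. Multiplying by $e^{-\theta\cdot(k+1/2)}$ and summing over $k$, we get, order by order in $\hbar^{1/2}$,
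\begin{equation}\label{tr}
Z[\dd F_W(\dot c)]=\mathrm{Tr}(\dot{\mathcal P}_\hbar\mathcal K_1),\qquad\mathcal K_t=e^{it\hat G/\hbar}e^{-\theta\cdot\hat I^0/\hbar}e^{-it\hat G/\hbar}.
\end{equation}

By Mehler's formula, the kernel of $\mathcal K_0$ is $(2\pi\hbar)^{-d/2}a_0e^{-\Sigma_0/\hbar}$. Here $\Sigma_0$ generates $\phi_\theta^0$, and $a_0\in\K\setminus\{0\}$. We solve $\partial_t\mathcal K_t=\frac i\hbar[\hat G,\mathcal K_t]$ with the Ansatz $(2\pi\hbar)^{-d/2}a_te^{-\Sigma_t/\hbar}$. The eikonal equation is \eqref{HJ}, for the symbol $G|_{\hbar=0}$, so $\Sigma_1=\Sigma$. The remaining equation has the form $\partial_ta_t=\mathcal T_ta_t$, where $\mathcal T_t$ raises the degree by at least one because $G\in\grandO_3$. It is solved degree by degree, and $a_1=a_0+\grandO_1\in\K[[x,y,\hbar]]$.

It remains to take $m_{j\beta}=\hbar^j(\hbar D_x)^\beta\mathcal K_1(x,y)|_{y=x}$ in \eqref{tr}.
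\end{proof}

\section{\textbf{Properties of generic wells}}

Let $G_3$ be the cubic polynomial such that $H_3=\{G_3,H_2\}$. Then $I_j=I_j^0+\{G_3,I_j^0\}+\grandO_4$. We denote by $C=G_3|_L$ the restriction of $G_3$ to $L$.

\begin{lemma}\label{generic}
Let $W$ be a labelled generic formal well.
\begin{itemize}
\item[(i)] The forms $Q_j$ have no common zero except $0$. Thus $Q:\C^d\to\C^d$ is a finite map of degree $2^d$.
\item[(ii)] The cubic form $C$ separates the points of a generic fiber of $Q$.
\item[(iii)] In classes \textup{(I)} and \textup{(II)}, there is a non-empty Zariski open set $\mathcal U\subset(\C^*)^d$ of regular values of $Q$ with the following property. If $\xi,\nu\in L\setminus\{0\}$ and
\begin{equation}\label{pair}
Q(\nu+\xi)=Q(\nu-\xi)\in\mathcal U,
\end{equation}
then $\J_j\xi\neq0$ for all $j$, and $\dd Q(\xi)$ has rank $d-1$.
\end{itemize}
\end{lemma}

\begin{proof}
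Properties (i) and (ii) are Zariski open conditions on the $3$-jet, defined over $\Qb$ and independent of the labelling. So one example is enough. Take $g$ flat, $A=0$ and $V=\sum(v_jx_j^2+x_j^3)$, which belongs to all the classes. Then $Q_j=p_j^2/\omega_j$. Moreover $G_3$ is a sum of nonzero multiples of $3v_jx_j^2p_j+2p_j^3$. Hence $C=\sum\gamma_jp_j^3$ with all $\gamma_j\neq0$, and $C$ separates the points $(\pm p_1,\dots,\pm p_d)$ for generic $p$.

Property (iii) only depends on the position of $L$ in the coordinates $(z,\zeta)$. By Lemma \ref{lagr} in the Appendix, it holds on a non-empty Zariski open set of Lagrangian planes. A generic pair $(\omega,L)$ comes from a $2$-jet of class (II). Indeed, in symplectic coordinates such that $L=\{x=0\}$ and $H_2|_L=|p|^2$, we have $H_2=|p-\mathsf Ax|^2+V_2(x)$ for some matrix $\mathsf A$. A gauge transformation makes $\mathsf A$ skew-symmetric, and a complex rotation diagonalizes a generic $V_2$. So (iii) holds on a non-empty Zariski open set of $2$-jets.
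\end{proof}

We call \emph{regular pair} a pair $(\xi,\nu)$ of nonzero vectors satisfying \eqref{pair}. Then $(\nu,\xi)$ is also a regular pair. The vectors $\xi$ and $\nu$ are independent, and the kernel of $\dd Q(\xi)$ is $\C\nu$.

We shall use three consequences of (i). First, a polynomial which is constant on the generic fibers of $Q$ is a polynomial in $Q$, since it is $2^{-d}$ times its trace. Second, by B\'ezout's theorem, a hyperplane contains at most $2^{d-1}$ points of a fiber. So a regular fiber spans $\C^d$, and for any polynomial $\Gamma(x,u)$,
\begin{equation}\label{span}
p\cdot(\partial_x\Gamma)(x,Q(p))\equiv0\quad\Longrightarrow\quad\partial_x\Gamma=0.
\end{equation}
Third, by \eqref{leading}, the ring $\K[[x]]$ is a free module of rank $2^d$ over $\K[[u]]$. We denote by $\chi\in\K[[u]][\sigma]$ the characteristic polynomial of the multiplication by $S$. It is monic of degree $2^d$, and $\chi(u,S)=0$.

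\begin{lemma}\label{primitive}
The series $S$ generates the fraction field of $\K[[x]]$ over that of $\K[[u]]$. In other words, $\chi$ is irreducible.
\end{lemma}

\begin{proof}
Consider $\tilde S=S-\sum u_j\sinh\theta_j$. The vector field
$$\sum_j\sinh\theta_j\,\partial_{\theta_j}=-\sum_js_j\partial_{s_j},$$
acting at fixed $x$, generates the scaling $(\xi,s)\mapsto(\lambda\xi,s/\lambda)$ of the linear loops. This scaling fixes $w$. In terms of the linear loop above $x$, Lemma \ref{varS} gives
$$S=-ix\cdot\xi-2i\,\partial_\xi G_3(w)-2i\,C(\xi)+\grandO_4,$$
where $\partial_\xi$ is the derivative in the direction $\xi$. Hence $\tilde S=4i\,C(\xi)+\grandO_4$.

Suppose that $\tilde S$ satisfies a non-trivial polynomial equation of degree less than $2^d$ over $\K[[u]]$. Its part of lowest degree in $x$ is a non-trivial equation of degree less than $2^d$ for $C$ over $\K[Q]$. This contradicts Lemma \ref{generic}(ii).
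\end{proof}

\section{\textbf{The normal form determines the action}}

From now on, $W$ and $W'$ are as in Theorem \ref{core}. The objects attached to $W'$ carry a prime.

\subsection{A differential equation for the variations}

Let $\mathcal D$ be the ring of formal series in $\hbar$ and $-\hbar\partial_{\theta_1},\dots,-\hbar\partial_{\theta_d}$, with coefficients in $\K$. It acts on $\K[[\hbar]]$, $\mathcal M$ and $\mathcal M'$, since each generator raises the degree by two. The operator $E=\hbar^2\partial_\hbar$ also acts on these three spaces. On $\hbar^j\mathcal M/\hbar^{j+1}\mathcal M\simeq\K[[x]]$, the operators $-\hbar\partial_{\theta_k}$ and $E$ are the multiplications by $u_k$ and $S$.

The element $\hbar$ is central in $\mathcal D$, the ring $\mathcal D$ is $\hbar$-adically complete, and $\mathcal D/\hbar\mathcal D=\K[[u]]$. Hence $\mathcal D$ is left Noetherian. Likewise $\mathcal M'$ is a finitely generated $\mathcal D$-module, because it is complete and $\mathcal M'/\hbar\mathcal M'$ is finite over $\K[[u]]$.

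\begin{proposition}\label{annihilator}
We have $\chi'(u,S)=0$.
\end{proposition}

\begin{proof}
Lift the coefficients of $\chi'$ to $\mathcal D$, and replace $\sigma$ by $E$. We obtain an operator $\mathcal X$ which maps $\hbar^j\mathcal M'$ into $\hbar^{j+1}\mathcal M'$ for all $j$, since $\chi'(u',S')=0$.

Let $m'=(m'_{j\beta})$ be the family given by Proposition \ref{trace} for $W'$. The elements $\hbar^{-k}\mathcal X^km'$, $k\geq0$, belong to a finite direct sum of copies of $\mathcal M'$. This module is Noetherian. So there are $n\geq 1$ and $R_0,\dots,R_{n-1}\in\mathcal D$ such that
$$\hbar^{-n}\mathcal X^nm'=\sum_{k<n}R_k\hbar^{-k}\mathcal X^km'.$$
In other words, all the $m'_{j\beta}$ are annihilated by
$$R=\mathcal X^n-\sum_{k<n}\hbar^{n-k}R_k\mathcal X^k.$$
The operator $R$ commutes with the integral and with the multiplication by elements of $\C[[x]]$. Therefore $R\,Z[\dd F_{W'}(\dot c')]=0$ for every variation $\dot c'$. By Lemma \ref{tangent} and Proposition \ref{trace},
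\begin{equation}\label{moments}
\int x^\alpha\,Rm_{00}\,\dd x=0\qquad\text{for all }|\alpha|\geq3.
\end{equation}

We claim that $Rm_{00}=0$. Otherwise, let $b(x,\hbar)\neq0$ be the homogeneous term of lowest degree of its amplitude. The term of lowest order in \eqref{moments} shows that the polynomial $x_1^3\,b(x,1)$ is orthogonal to all polynomials, for the Gaussian expectation defined by the quadratic part of $S$. This pairing is non-degenerate, as one sees with Hermite polynomials. So $b=0$, a contradiction.

Reducing $Rm_{00}=0$ modulo $\hbar$, we get $\chi'(u,S)^n\,a|_{\hbar=0}=0$ in the integral domain $\K[[x]]$. Since $a$ is invertible, the result follows.
\end{proof}

\subsection{The change of variables}

\begin{corollary}\label{kappa}
There is a formal diffeomorphism $x\mapsto\kappa(x,\theta)$, with coefficients in $\K$, such that
\begin{equation}\label{eqkappa}
S'(\kappa(x,\theta),\theta)=S(x,\theta),\qquad(\partial_\theta S')(\kappa(x,\theta),\theta)=\partial_\theta S(x,\theta).
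\end{equation}
\end{corollary}

\begin{proof}
By Lemma \ref{primitive} and Proposition \ref{annihilator}, $\chi=\chi'$. So there is an isomorphism between the fraction fields of the two copies of $\K[[x]]$, which is the identity on $\K$ and sends $(u',S')$ to $(u,S)$. The ring $\K[[x]]$ is normal and finite over $\K[[u]]$. It is therefore the integral closure of $\K[[u]]$ in its fraction field. Hence the isomorphism restricts to an automorphism of the $\K$-algebra $\K[[x]]$, that is, to a substitution.
\end{proof}

\section{\textbf{Reconstruction of the Hamiltonian}}

We now transform $W'$ by formal changes of coordinates, gauge transformations and time reversal, until $H'=H$. These operations preserve the normal form. They also preserve \eqref{eqkappa}, if we compose $\kappa$ with the changes of coordinates. The well $W$ is never modified. We treat classes (I) and (II) first, and the other two in section \ref{noB}.

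\subsection{The quadratic part}

\begin{lemma}\label{quadratic}
After transforming $W'$, we have $H_2'=H_2$ and $\kappa=x+\grandO_2$.
\end{lemma}

\begin{proof}
The linear part of $\kappa$ identifies the linear loops of the two wells. It thus induces a $\K$-linear isomorphism $\xi\mapsto\xi'$, and $Q_j'(\xi')=Q_j(\xi)$ by \eqref{leading} and \eqref{eqkappa}. By unique factorization, this isomorphism is the restriction to $L$ of a linear map $\Psi$ of the phase space such that, for each $j$ and some $\mu_j\in\K^*$,
$$(z_j',\zeta_j')\circ\Psi=(\mu_jz_j,\mu_j^{-1}\zeta_j)\qquad\text{or}\qquad(z_j',\zeta_j')\circ\Psi=(\mu_j\zeta_j,\mu_j^{-1}z_j).$$

Let $\Lambda$ be the set of indices of the first type. Both $L$ and $\Psi L$ are Lagrangian, so $\sum_{j\in\Lambda}\dd z_j\wedge\dd\zeta_j$ vanishes on $L$. The projections $L_1$, $L_2$ of $L$ on the coordinates indexed by $\Lambda$ and by its complement are then isotropic. By dimension, $L=L_1\oplus L_2$. If both summands were nonzero, generic vectors $\xi\in L_1$, $\nu\in L_2$ would contradict Lemma \ref{generic}(iii). So all indices are of the same type. Time reversal exchanges $z_j'$ and $\zeta_j'$ and preserves $S'$, so we may assume that they are all of the first type.

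By Lemma \ref{generic}(i), $L$ is a graph $z=\T\zeta$ with $\T_{jj}\neq0$, and similarly for $W'$. Then $\T'_{jj}=\mu_j^2\T_{jj}$, so $\mu_j\in\C$. Thus $\Psi$ is a symplectic map which does not depend on $\theta$, preserves $\{x=0\}$, and satisfies $H_2'\circ\Psi=H_2$. It is the composition of a linear change of coordinates and a gauge transformation. It sends linear loops to linear loops, so this change of coordinates is the linear part of $\kappa$. We apply it to $W'$.
\end{proof}

\subsection{The linearized equations}\label{seclin}

We argue by induction. Assume that $H'=H+\grandO_N$ for some $N\geq3$, and that $\kappa=x+\grandO_2$. The classical normal forms are equal. So we can solve, degree by degree,
$$H'=H\circ\exp X_G,\qquad G=G_N+G_{N+1}+\cdots.$$
Indeed, at each step the lowest term of the remaining difference contains no monomial in $I^0$, since such a monomial would change the normal form. We are free to add a polynomial in $I^0$ to $G_N$. By uniqueness of the actions, $I'=I\circ\exp X_G$. Since $H$ and $H'$ have degree two in $p$,
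\begin{equation}\label{degp}
\deg_p\{H_2,G_N\}\leq2.
\end{equation}
Our aim is to show that $G_N$ can be chosen affine in $p$.

We shall use $(x,\xi)$ as coordinates on the set of loops. The covectors $\nabla Q_j(\xi)$ are independent for generic $\xi$, so \eqref{position} defines a birational map $(x,s)\mapsto(x,\xi)$ for the linear loops. Hence, for the loops of $H$, any series of homogeneous rational functions of $x$ with coefficients in $\C(s)$ can be rewritten as a series of homogeneous rational functions of $(x,\xi)$. For example, $\bar p=\bar p_1+\bar p_2+\cdots$ is obtained by solving
\begin{equation}\label{pbar}
I(x,\bar p+\xi)=I(x,\bar p-\xi)
\end{equation}
degree by degree. Let $\mathcal E$ be the Euler field $\sum\xi_k\,\partial/\partial\xi_k$, at fixed $x$. It is a combination of the $\partial_{\theta_j}$, whose coefficients are series of the above type with no term of negative degree.

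We say that a polynomial $G$ has \emph{property} (H) if $[G]_0$ is homogeneous of degree one in $\xi$ at fixed $x$. By \eqref{linloop}, this means that
\begin{equation}\label{H}
\lambda\mapsto G(w+\lambda\xi)-G(w-\lambda\xi)\quad\text{is linear, whenever }w=\sum_js_j\J_j\xi,\ \xi\in L.
\end{equation}

\begin{lemma}\label{linearized}
\begin{itemize}
\item[(i)] We have $\mathcal E[G]=[G]+\grandO_{2N-2}$. In particular $G_N$ has property \textup{(H)}.
\item[(ii)] Let $\xi\in L$ and $e\in\C^d$ satisfy $\sum e_j\nabla Q_j(\xi)=0$. Then $e\cdot\partial_s[G_N]_0(\xi,s)=0$ for all $s$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{varS}, $S'-S=-i[G]+\grandO_{2N-2}$. Write $\kappa=x+Y$. The second equation in \eqref{eqkappa} gives $u\circ\kappa-u\in\grandO_N$. The Jacobian of the quadratic part of $u$ is not identically zero, so $Y\in\grandO_{N-1}$. Expanding \eqref{eqkappa} and using $\partial_xS=-2i\xi$, we obtain
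\begin{equation}\label{Yeq}
[G]=-2\,Y\cdot\xi+\grandO_{2N-2},\qquad\partial_{\theta_j}[G]=-2\,Y\cdot\partial_{\theta_j}\xi+\grandO_{2N-2}.
\end{equation}
Since $\mathcal E\xi=\xi$, this gives (i).

For (ii), take the terms of degree $N$ in \eqref{Yeq}. The corresponding part of $Y$ is a polynomial in $x$, whose coefficients are regular for generic $s$. By \eqref{position}, moving $s$ in the direction $e$ at fixed $\xi$ does not move $x$. So this is a variation of $\theta$ at fixed $x$ which leaves $\xi$ constant. The second equation in \eqref{Yeq} gives the result for generic $s$, hence for all $s$.
\end{proof}

\subsection{Solutions of the linearized equations}

\begin{lemma}\label{classification}
A polynomial $G$ with property \textup{(H)} can be written $G=\Gamma(x,I^0)+G^\flat$, where $\Gamma$ is a polynomial and $\deg_pG^\flat\leq2$.
\end{lemma}

\begin{proof}
Let $m=\deg_pG\geq3$, and let $\Theta(x,p)$ be the part of $G$ of degree $m$ in $p$. Fix $x$. Let $p\neq\tilde p$ be two points of a fiber of $Q$ above $\mathcal U$, and set $\xi=(p-\tilde p)/2$, $\nu=(p+\tilde p)/2$. We have $\J_j\xi\neq0$ for all $j$. This follows from Lemma \ref{generic}(iii) if $\nu\neq0$, and from $Q_j(p)\neq0$ if $\nu=0$.

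The point $\tilde p$ is regular for $Q$. So, for small $\rho$, there is $\tilde p_\rho\to\tilde p$ such that $I^0(\rho x,\tilde p_\rho)=I^0(\rho x,p)$. Write the two points $(x,p/\rho)$ and $(x,\tilde p_\rho/\rho)$ as $w_\rho\pm\xi_\rho$. They have the same actions, so $w_\rho$ and $\xi_\rho$ are orthogonal for each form $z_j\zeta_j$. In the plane $(z_j,\zeta_j)$, the orthogonal of the nonzero component of $\xi_\rho$ is spanned by $\J_j\xi_\rho$. Hence $w_\rho$ has the form required in \eqref{H}. Multiplying by $\rho^m$ and letting $\rho\to0$, we find that
\begin{equation}\label{top}
\lambda\mapsto\Theta(x,\nu+\lambda\xi)-\Theta(x,\nu-\lambda\xi)\quad\text{is linear.}
\end{equation}

Taking $\tilde p=-p$ shows that $m$ is even, so $m\geq4$. Now let $(\xi,\nu)$ be a regular pair, and set
$$\delta(a,b)=\Theta(x,a\nu+b\xi)-\Theta(x,a\nu-b\xi).$$
By \eqref{top}, $\delta$ is a multiple of $a^{m-1}b$. Since $\Theta$ is even in $p$, we also have $\delta=\Theta(x,b\xi+a\nu)-\Theta(x,b\xi-a\nu)$. By \eqref{top} for the pair $(\nu,\xi)$, $\delta$ is a multiple of $ab^{m-1}$. Hence $\delta=0$.

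So $\Theta(x,\cdot)$ is constant on the generic fibers of $Q$, and $\Theta=\Gamma_1(x,Q(p))$ for a polynomial $\Gamma_1$. Since $[\Gamma_1(x,I^0)]_0=0$, the polynomial $G-\Gamma_1(x,I^0)$ has property (H), and it has lower degree in $p$. We conclude by induction on $m$.
\end{proof}

We denote by
$$K_0(x,p)=|x|^2|p|^2-(x\cdot p)^2$$
the square of the angular momentum. If $K$ is quadratic in $p$, we write $K(x)(\cdot,\cdot)$ for its polar form.

\begin{lemma}\label{killing}
Up to a polynomial in $I^0$ and a polynomial affine in $p$, we have $G_N=0$ if $N\neq4$, and $G_N=\epsilon K_0$ for some $\epsilon\in\C$ if $N=4$.
\end{lemma}

\begin{proof}
Write $G_N=\Gamma(x,I^0)+G^\flat$ as in Lemma \ref{classification}, where all the terms of $\Gamma$ have degree at least two in $I^0$. We have
$$\{H_2,\Gamma(x,I^0)\}=\partial_pH_2\cdot(\partial_x\Gamma)(x,I^0),\qquad\deg_p\{H_2,G^\flat\}\leq3.$$
Looking at the terms of highest degree in $p$, we deduce from \eqref{degp} and \eqref{span} that $\partial_x\Gamma=0$.

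Let $K$ be the part of $G^\flat$ which is quadratic in $p$. It has degree $N-2$ in $x$. The terms of degree three in $p$ in \eqref{degp} give $p\cdot\partial_xK=0$. So $K$ is a Killing tensor of order two of the Euclidean metric. Such tensors have degree at most two in $x$. This settles the case $N\geq5$.

Let $N\in\{3,4\}$ and let $(\xi,\nu)$ be a regular pair. As in the previous proof, $\nu=\sum e_j\J_j\xi$ for some $e$. Since $\nu\in L$, we have $\sum e_j\nabla Q_j(\xi)=0$. Moving $s$ in the direction $e$ moves $w$ in the direction $\nu$. Thus Lemma \ref{linearized}(ii) reads
$$K(x)(\xi,\nu)=0\qquad\text{for all }x\in\mathrm{span}\{\nabla Q_j(\xi)\}.$$
This span is the hyperplane $\{x\cdot\nu=0\}$. Exchanging $\xi$ and $\nu$, we see that the polynomial $x\mapsto K(x)(\xi,\nu)$ is divisible by $(x\cdot\xi)(x\cdot\nu)$. Therefore
\begin{equation}\label{divisible}
K(x)(\xi,\nu)=-\epsilon(\xi,\nu)\,(x\cdot\xi)(x\cdot\nu),
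\end{equation}
where $\epsilon=0$ if $N=3$.

If $N=4$, we claim that $\epsilon$ is constant. Consider
$$\mathcal Y=\{([\xi],[\nu])\in\mathbf P^{d-1}\times\mathbf P^{d-1}:\nabla Q_j(\xi)\cdot\nu=0\text{ for all }j\}.$$
Every component of $\{Q(p)=Q(\tilde p)\}$ has dimension at least $d$ and maps finitely to $\C^d$. So regular pairs are dense in $\mathcal Y$. Hence \eqref{divisible} defines a regular function $\epsilon$ on the projective variety $\mathcal Y$, which is locally constant. If $d\geq3$, then $\mathcal Y$ is connected: it is cut out by $d$ hyperplanes in the Segre variety, whose dimension is $2d-2>d$ (see \cite[Section 3.3]{La}). If $d=2$, then $\mathcal Y$ consists of two points exchanged by the symmetry $\xi\leftrightarrow\nu$, which preserves $\epsilon$. The claim follows.

For regular pairs $\xi\cdot\nu=0$, because $|p|^2=\sum\omega_jQ_j$. So, in both cases, $K-\epsilon K_0$ is constant on the generic fibers of $Q$. It is thus of the form $\sum\ell_j(x)Q_j(p)$, with $\ell_j$ homogeneous of positive degree. It is also a Killing tensor, so it vanishes by \eqref{span}.
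\end{proof}

\subsection{The exceptional solution}

The linear loops do not exclude $K_0$. We exclude it at the next order, using that $H_3$ is generic.

\begin{lemma}\label{exception}
If $N=4$ and $G_4=\epsilon K_0$, then $\epsilon=0$.
\end{lemma}

\begin{proof}
Assume that $\epsilon\neq0$. In normal coordinates, $H_3$ is affine in $p$, so $\{H_3,K_0\}$ has degree at most two in $p$. The terms of degree five in $H'=H\circ\exp X_G$ then show that $\tilde G=G_5/\epsilon$ satisfies
\begin{equation}\label{cond1}
\deg_p\{H_2,\tilde G\}\leq2.
\end{equation}

Next we compute the term of degree five of $[G]$, in the variables $(x,\xi)$. We have $[K_0]=4K_0(x)(\xi,\bar p)$. Let $I_j^{(3)}=\{G_3,I_j^0\}$ be the cubic part of $I_j$, where $H_3=\{G_3,H_2\}$ as in section 4. The terms of degree three in \eqref{pbar} are
$$\nabla Q_j(\xi)\cdot\bar p_2+\partial_\xi I_j^{(3)}(w)+I_j^{(3)}(0,\xi)=0,$$
where $w=(x,\bar p_1)$ is homogeneous of degree zero in $\xi$. So $\bar p_2$ is the sum of a term of degree zero in $\xi$ and of the solution $y(\xi)$ of
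$$\nabla Q_j(\xi)\cdot y(\xi)=-I_j^{(3)}(0,\xi),\qquad1\leq j\leq d.$$
Since $2N-2=6$, Lemma \ref{linearized}(i) applies in degree five. It says that
\begin{equation}\label{cond2}
[\tilde G]_0+4K_0(x)(\xi,y(\xi))\quad\text{is homogeneous of degree one in }\xi.
\end{equation}

Fix $H_2$. Then $y$ depends linearly on $H_3$, which ranges over the polynomials $a(x)\cdot p+v(x)$, with $a$ quadratic, $a(x)\cdot x=0$ and $v$ cubic. The $H_3$ for which \eqref{cond1} and \eqref{cond2} have a solution $\tilde G$, homogeneous of degree five, form a linear subspace. Its equations have coefficients algebraic over the coefficients of $H_2$. Since $W$ is generic, we reach a contradiction if we find one $H_3$ outside this subspace.

Let $K_1=p_1(x_1p_2-x_2p_1)$, where $p_1$, $p_2$ are here the first two components of $p$. Then $p\cdot\partial_xK_1=0$, so $\deg_p\{K_1,H_2\}\leq2$. By the existence of normal coordinates and of the radial gauge, we can choose $G_3=K_1+X(x)\cdot p+\varphi(x)$, with $X$ quadratic and $\varphi$ cubic, so that $H_3=\{G_3,H_2\}$ has the required form. For this choice,
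$$I_j^{(3)}(0,\xi)=-\partial_xK_1(\xi)\cdot\nabla Q_j(\xi),\qquad\text{so}\qquad y(\xi)=\partial_xK_1(\xi).$$
Since $\xi\cdot y(\xi)=0$, we get
$$4K_0(x)(\xi,y(\xi))=-4(x\cdot\xi)K_1(x,\xi).$$
This differs from $[-2(x\cdot p)K_1]_0$ by a term homogeneous of degree one in $\xi$. So \eqref{cond2} means that $\tilde G-2(x\cdot p)K_1$ has property (H). By Lemma \ref{classification},
$$\tilde G=2(x\cdot p)K_1+\sum_{j,k}\ell_{jk}(x)I_j^0I_k^0+G^\flat,$$
with $\ell_{jk}=\ell_{kj}$ linear and $\deg_pG^\flat\leq2$. In \eqref{cond1}, the terms of degree five in $p$ give $\ell_{jk}=0$, by \eqref{span}. The terms of degree four then give $|p|^2K_1=0$, which is false.
\end{proof}

\subsection{Proof of Theorem \ref{core} in classes (I) and (II)}

By Lemma \ref{quadratic}, the induction hypothesis of section \ref{seclin} holds for $N=3$. Assume that it holds for some $N$. The part of $G_N$ which is affine in $p$ generates a change of coordinates tangent to the identity and a gauge transformation. We apply their inverse to $W'$. By Lemma \ref{killing}, we can then choose $G_N=0$, or $G_4=\epsilon K_0$ if $N=4$. In the latter case $\epsilon=0$ by Lemma \ref{exception}. So $H'=H+\grandO_{N+1}$.

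The composition of these transformations converges formally, and yields $H'=H$. Hence the original wells differ by a formal change of coordinates, a gauge transformation, and possibly the time reversal. Both satisfy \eqref{normalized}, and the $v_j$ are distinct. So the change of coordinates is linear and orthogonal, it is a signed permutation, and the gauge transformation is trivial. \qed

\subsection{The case $B=0$}\label{noB}

In classes (III) and (IV), we have $v_j=\omega_j^2/4$. After permuting the coordinates, $H_2'=H_2$ and $Q_j=p_j^2/\omega_j$. By \eqref{position}, \eqref{leading} and \eqref{eqkappa}, the linear part of $\kappa$ preserves each $x_j^2$. After changing the signs of some coordinates of $W'$, we get $\kappa=x+\grandO_2$.

We now argue by induction as in section \ref{seclin}, which does not use Lemma \ref{generic}(iii). The Hamiltonians $H$ and $H'$ are even in $p$, so $G_N$ can be chosen odd in $p$. The midpoint of a linear loop is $w=(x,0)$, and therefore $[G_N]_0=2G_N(x,\xi)$. Property (H) then says that $G_N$ is linear in $p$. So $G_N$ generates a change of coordinates, which preserves the condition $A'=0$ and allows us to pass from $N$ to $N+1$. We conclude as above. This completes the proof of Theorem \ref{core}. \qed

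\section{\textbf{Comparison of two spectra}}

\subsection{Proof of Theorem \ref{rational}}

We regard the $c_i$ as indeterminates. Let $\mathbf k=\Qb(c)$, and let $\mathbf k_0\subset\mathbf k$ be the fraction field of the algebra of spectral invariants. Suppose that $\Pi\notin\mathbf k_0$. The field $\mathbf k$ is countable and of characteristic zero. So there are two embeddings of $\mathbf k$ in $\C$ which fix $\Qb$, agree on $\mathbf k_0$, and differ on $\Pi$. They define two generic formal wells with the same spectral invariants.

The invariant polynomials of a finite group separate its orbits. So, for each degree, the two normal forms agree up to that degree after a change of labelling. One of the finitely many changes of labelling works for all degrees. By Theorem \ref{core}, the two wells differ by an element of $\Sym$. Hence $\Pi$ takes the same value on both, a contradiction.

Thus $\rho_0\Pi=\rho_1$ in $\mathbf k$, for spectral invariants $\rho_0$, $\rho_1$ with $\rho_0\neq0$ in $\mathbf k$. In particular $\rho_0$ does not vanish at generic wells. The identity holds at generic wells, and by continuity at every non-resonant well. \qed

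\subsection{Proof of Theorem \ref{main}}

By Sj\"ostrand's theorem, $e_j=e_j'$ for all $j$. The function
$$\sum_je^{-t(e_j-e_1)}=\prod_{k=1}^d(1-e^{-t\omega_k})^{-1}$$
determines the frequencies up to their order. So we may assume that $\omega'=\omega$, and $W'$ is non-resonant. The same theorem now gives
$$F(\hbar(k+\tfrac12),\hbar)=F'(\hbar(k+\tfrac12),\hbar)\qquad\text{for all }k\in\N^d.$$
The coefficient of each power of $\hbar$ is a polynomial in $k$, so $F=F'$.

Hence $W$ and $W'$ have the same spectral invariants. In Theorem \ref{rational}, we have $\rho_0(W')=\rho_0(W)\neq0$, and so $\Pi(W')=\Pi(W)$ for every $\Sym$-invariant polynomial $\Pi$. These polynomials separate the orbits of $\Sym$ on each space of finite jets. Since $\Sym$ is finite, one element of $\Sym$ maps the whole Taylor series of $W$ to that of $W'$. \qed

\subsection{Proof of Corollary \ref{analytic}}

In normal coordinates and in the radial gauge, the data are analytic. By Theorem \ref{main}, there is an isometry $\Phi$ between neighborhoods of the two minima such that $\Phi^*V'=V$ and $\Phi^*B'=\pm B$. A local isometry between complete, simply connected analytic Riemannian manifolds extends to a global isometry \cite[Chapter VI, Corollary 6.4]{KN}. The two identities extend by analytic continuation. \qed

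\appendix

\section{}

\begin{lemma}\label{lagr}
Let $d\geq2$. For $\T$ in a non-empty Zariski open set of symmetric matrices, the Lagrangian plane $L=\{z=\T\zeta\}$ has properties \textup{(i)} and \textup{(iii)} of Lemma \ref{generic}.
\end{lemma}

\begin{proof}
On $L$ we have $Q_j=\zeta_j(\T\zeta)_j$. Property (i) holds as soon as all the principal minors of $\T$ are nonzero.

Let $\mathcal Z$ be the set of triples $(\T,p,\tilde p)$ such that $p,\tilde p\in L$, $\tilde p\neq\pm p$ and $Q(p)=Q(\tilde p)\in(\C^*)^d$. We can write $p=(z,\zeta)$ and $\tilde p=(\tau z,\tau^{-1}\zeta)$, with $\tau$ an invertible diagonal matrix. This matrix is not scalar, since otherwise $\tau=\pm1$. So $\zeta$ and $\tau^{-1}\zeta$ are independent. Given $(z,\zeta,\tau)$, a symmetric matrix such that $\T\zeta=z$ and $\T\tau^{-1}\zeta=\tau z$ exists if and only if
\begin{equation}\label{compat}
\sum_jz_j\zeta_j(\tau_j-\tau_j^{-1})=0.
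\end{equation}
These matrices then form an affine space of dimension $\binom{d-1}2$. Equation \eqref{compat} is linear in $z$ with coprime coefficients, so it defines an irreducible hypersurface of $(\C^*)^{3d}$. Hence $\mathcal Z$ is irreducible, and
$$\dim\mathcal Z=3d-1+\binom{d-1}2=\binom{d+1}2+d.$$
This is the dimension of the space of pairs $(\T,Q(p))$. So it is enough to show that the conclusions of (iii), which are open conditions, hold at one point of $\mathcal Z$. The points where they fail will then project into a proper subvariety of the space of pairs.

Choose a point with $\tau_j\neq\pm1$ for all $j$, and let $\xi=(p-\tilde p)/2$, $\nu=(p+\tilde p)/2$. All the coordinates $z_j(\xi)$ and $\zeta_j(\xi)$ are nonzero, so $\J_j\xi\neq0$. In the coordinates $\zeta$ on $L$,
$$\dd Q(\xi)=\mathrm{diag}(\zeta_j(\xi))\,\mathsf S,\qquad\mathsf S=\T+\mathrm{diag}\big(z_j(\xi)/\zeta_j(\xi)\big).$$
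When $\T$ varies in its affine space, $\mathsf S$ ranges over the symmetric matrices such that $\mathsf S\zeta(\nu)=0$ and $\mathsf S\zeta(\xi)=2z(\xi)$. These are the symmetric forms on $\C^d/\C\zeta(\nu)$ which send one given nonzero vector to one given nonzero covector. A generic such form is non-degenerate. For this choice, $\dd Q(\xi)$ has rank $d-1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Be} M. V. Berry, Semi-classical mechanics in phase space: a study of Wigner's function, \emph{Phil. Trans. Roy. Soc. London A} 287 (1977).

\bibitem{CaG} J. Carlson, P. Griffiths, Infinitesimal variations of Hodge structure and the global Torelli problem, in \emph{Journ\'ees de G\'eom\'etrie Alg\'ebrique d'Angers}, 1980.

\bibitem{CV} L. Charles, S. V\~u Ng\d{o}c, Spectral asymptotics via the semiclassical Birkhoff normal form, \emph{Duke Math. J.} 143 (2008).

\bibitem{CG} Y. Colin de Verdi\`ere, V. Guillemin, A semi-classical inverse problem I: Taylor expansions, in \emph{Geometric aspects of analysis and mechanics}, Progr. Math. 292, 2011.

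\bibitem{CDT} D. Cox, R. Donagi, L. Tu, Variational Torelli implies generic Torelli, \emph{Invent. Math.} 88 (1987).

\bibitem{DS} M. Dimassi, J. Sj\"ostrand, \emph{Spectral asymptotics in the semi-classical limit}, Cambridge University Press, 1999.

\bibitem{Do} R. Donagi, Generic Torelli for projective hypersurfaces, \emph{Compositio Math.} 50 (1983).

\bibitem{FHS} D. Farrell, A. Holloway, N. Savale, Inverse spectral results for the magnetic Schr\"odinger operator in low dimensions, arXiv:2610.01479.

\bibitem{GU1} V. Guillemin, A. Uribe, Some inverse spectral results for semi-classical Schr\"odinger operators, \emph{Math. Res. Lett.} 14 (2007).

\bibitem{GU2} V. Guillemin, A. Uribe, Some inverse spectral results for the two-dimensional Schr\"odinger operator, in \emph{Geometry and analysis, No. 1}, Adv. Lect. Math. 17, 2011.

\bibitem{GW} V. Guillemin, Z. Wang, Semiclassical spectral invariants for Schr\"odinger operators, \emph{J. Differential Geom.} 91 (2012).

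\bibitem{He} H. Hezari, Inverse spectral problems for Schr\"odinger operators, \emph{Comm. Math. Phys.} 288 (2009).

\bibitem{ISZ} A. Iantchenko, J. Sj\"ostrand, M. Zworski, Birkhoff normal forms in semi-classical inverse problems, \emph{Math. Res. Lett.} 9 (2002).

\bibitem{KN} S. Kobayashi, K. Nomizu, \emph{Foundations of differential geometry}, Vol. I, Interscience, 1963.

\bibitem{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{Ma} H. Matsumoto, Semiclassical asymptotics of eigenvalues for Schr\"odinger operators with magnetic fields, \emph{J. Funct. Anal.} 129 (1995).

\bibitem{Mo} L. Morin, A semiclassical Birkhoff normal form for symplectic magnetic wells, arXiv:1907.03493.

\bibitem{RV} N. Raymond, S. V\~u Ng\d{o}c, Geometry and spectrum in 2D magnetic wells, \emph{Ann. Inst. Fourier} 65 (2015).

\bibitem{Sj} J. Sj\"ostrand, Semi-excited states in nondegenerate potential wells, \emph{Asymptotic Anal.} 6 (1992).

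\bibitem{Ze} S. Zelditch, Inverse spectral problem for analytic domains, II: $\Z_2$-symmetric domains, \emph{Ann. of Math.} 170 (2009).

\end{thebibliography}

\end{document}
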